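# Algebraic K-theory of log rings and the cyclotomic trace

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct algebraic K-theory for arbitrary prelog rings, with a multiplicative trace to Rognes' logarithmic topological cyclic homology, and prove the theorems of Goodwillie, McCarthy and Clausen–Mathew–Morrow for it. For a log regular scheme it is the K-theory of the locus where the log structure is trivial. For every valuation ring it is the K-theory of the fraction field, so trace methods extend from local fields to all henselian valued fields of positive residue characteristic. We also compute the K-groups of log truncated polynomial algebras and prove the cdh descent conjecture of Park and Østvær.

## 1. Introduction

For a prelog ring $(A,M)$, Rognes [Ro] defined
$$\mathrm{logTHH}(A,M)=\mathrm{THH}(A)\otimes_{\mathbb S[B^{cy}M]}\mathbb S[B^{rep}M],\qquad B^{rep}M=M\times_{M^{gp}}B^{cy}M^{gp}\simeq M\times BM^{gp}.$$
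This is a cyclotomic spectrum, and the resulting $\mathrm{logTC}$ is computable by prismatic methods [BLPO]. Park and Østvær [PØ] carry this out for $(k[x]/x^e,\mathbb N)$ and leave the K-theory open. To pass from such calculations to K-theory one needs logarithmic forms of the theorems comparing $K$ with $\mathrm{TC}$. We prove them here.

### Previous results

* Hesselholt and Madsen [HM] compared the K-theory of a complete discretely valued field of mixed characteristic, with perfect residue field, to a logarithmic form of TC.
* Park [Pa, Theorems E–G] constructed a multiplicative trace $K(X-\partial X)\to \mathrm{logTC}(X)$ for regular $X$ with strict normal crossings boundary. He proved that it is a $p$-adic equivalence when $X$ is strictly henselian of residue characteristic $p$. He also treats smooth normal crossings pairs over a base. In [PØ], K-theory of other log rings is defined by left Kan extension.
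* Lundemo [Lu] identified the residue sequence in $\mathrm{logTHH}$ for one nonzerodivisor with the cofibre sequence of the transfer. Binda, Lundemo, Merici and Park [BLMP] use a trace from log homotopy K-theory with $\mathbb Q_p$-coefficients.
* Constructions through dualizable categories, in the spirit of Vaintrob, are reported in [Lu] and [HL]: one by Scholze, and one in a work entitled *Algebraic K-theory of log schemes via toric mirror symmetry*. I have not seen these, and they may overlap with the fine and saturated (fs) case of the results below.

### New results

**Theorem A.** There is a functor $(A,M)\mapsto K(A,M)$ from all prelog rings to $\mathbb E_\infty$-rings, with a natural $\mathbb E_\infty$-map $\mathrm{tr}\colon K(A,M)\to\mathrm{logTC}(A,M)$. For $M=0$ these are nonconnective K-theory and the cyclotomic trace. Moreover:

1. For $x\in A$, with derived quotient $A/\!/x$, there is a cofibre sequence $K(A/\!/x,M)\to K(A,M)\to K(A,M\oplus\mathbb N x)$.
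2. The functor extends to schemes with a Zariski log structure, and is computed by any integral chart.
3. If $(X,\mathcal M)$ is noetherian and log regular, possibly with singular underlying scheme, then $K(X,\mathcal M)\simeq K(X_{\rm triv})$.

**Theorem B.** Let $(A,M)$ be a prelog ring, $I\subset A$ an ideal and $p$ a prime. Consider the square
$$\begin{array}{ccc}K(A,M)&\to&\mathrm{logTC}(A,M)\\ \downarrow&&\downarrow\\ K(A/I,M)&\to&\mathrm{logTC}(A/I,M).\end{array}$$

1. If $(A,I)$ is henselian, the square is cartesian after $p$-completion.
2. If $I$ is nilpotent, the left fibre is rationally the suspension of the corresponding fibre for log cyclic homology $(\mathrm{logTHH}\otimes\mathbb Q)_{hS^1}$. If in addition $M$ is fs, the square is cartesian integrally.
3. If $A$ is strictly henselian of residue characteristic $p$, then $\mathrm{tr}$ is a $p$-adic equivalence.
4. If $M$ is fs, the fibre of $\mathrm{tr}$ is a cdh sheaf on schemes over $\mathbb Z[M]$.

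**Theorem C.** Let $V$ be any valuation ring, with fraction field $F$, residue field $k$ and value group $\Gamma$. Put $M=V\setminus 0$.

1. $K(V,M)\simeq K(F)$.
2. Suppose that $V$ is henselian and $\operatorname{char}k=p$. Then $K(F)/p\to\mathrm{logTC}(V,M)/p$ is an isomorphism on $\pi_n$ for $n\ge\log_p[k:k^p]+\dim_{\mathbb F_p}\Gamma/p$. It is an equivalence if $k$ is separably closed.
3. If $V$ is non-discrete of rank one, there is a cartesian square
$$\begin{array}{ccc}K(V)&\to&K(F)\\ \downarrow&&\downarrow\\ K(k)&\to&K(k)\otimes_{\mathbb S[BV^\times]}\mathbb S[BF^\times].\end{array}$$

Part 3 is a form of Quillen's localization sequence for non-discrete valuations. No local uniformization is used.

**Theorem D.**

1. For a perfect field $k$ of characteristic $p$ and $e\ge 1$,
$$K_n(k[x]/x^e,\mathbb Nx)\cong K_n(k)\oplus K_{n-1}(k)\oplus\begin{cases}\mathbb W_{em-1}(k)&n=2m-1>0,\\0&\text{otherwise.}\end{cases}$$
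2. Conjecture 6.3 of [PØ] holds: $\mathbb Q_p^{\rm syn}(i)$ is a strict cdh sheaf on quasi-compact quasi-separated fs log schemes over $\mathbb F_p$.

Proposition 5.3 relates our K-theory to the Kan extension recipe of [PØ]. We do not compare our trace with Park's.

### Conventions and quoted results

Rings and monoids are commutative. They may be animated, except that the statements of Theorems B–D concern ordinary ones. Schemes are quasi-compact, quasi-separated and possibly derived. Tensor and fibre products are derived. A *free* monoid is one isomorphic to some $\mathbb N^r$.

An $R$-linear category is a $\mathrm{Perf}(R)$-module in small idempotent complete stable $\infty$-categories. Let $E$ be a functor from $\mathbb Z$-linear categories to spectra or to cyclotomic spectra.

* $E$ is *additive* if it turns semiorthogonal decompositions into sums.
* $E$ is *localizing* if it turns exact sequences into fibre sequences.
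* $E$ is *truncating* if it is localizing and $E(R)\simeq E(\pi_0R)$ for connective $\mathbb E_1$-algebras $R$.

We do not assume that $E$ preserves filtered colimits. The theories $\mathrm{HC},\mathrm{HC}^-,\mathrm{HP}$ are always those of the rationalized category. We use the following results.

**(Q1)** A truncating invariant of schemes depends only on the underlying classical scheme, is invariant under nilpotent thickenings, and satisfies cdh descent [LT, §3 and Appendix A]. The invariants $K^{\inf}=\mathrm{fib}(K\to\mathrm{TC})$ [DGM], $\mathrm{fib}(K_{\mathbb Q}\to\mathrm{HC}^-)$ and $\mathrm{HP}$ (Goodwillie), and $KH$ are truncating; see [LT, §3].

**(Q2)** [CMM] The functor $\mathrm{TC}/p$ commutes with colimits of connective cyclotomic spectra. For a henselian pair $(A,I)$ we have $K^{\inf}(A)/p\simeq K^{\inf}(A/I)/p$. For a field $k$ of characteristic $p$, the group $\pi_n(K^{\inf}(k)/p)$ is a quotient of $\Omega_k^{n+2}$, and it vanishes if $k$ is separably closed. The last statement rests on work of Geisser–Levine and Geisser–Hesselholt.

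## 2. The construction

Let $P$ be an integral monoid and $G=P^{gp}$. Define a category $C_n(P)$ as follows. Its set of objects is $G^{n+1}/G$, the quotient by the diagonal. A morphism $a\to b$ is an element $f\in P^{n+1}$ with $a+f=b$. Composition is addition.

Deleting and repeating coordinates makes $C_\bullet(P)$ a simplicial category, and addition makes it a commutative monoid in simplicial categories. The category $C_0(P)$ has one object, with endomorphism monoid $P$. The objects of $C_\bullet(P)$ form the simplicial group $BG$. This is a monoid version of the strings of weak equivalences used in [HM].

For a small category $C$, let $\langle C\rangle$ be the category of compact objects in $\mathrm{Fun}(C^{op},D(\mathbb Z))$. The functor $C\mapsto\langle C\rangle$ is symmetric monoidal, and $\langle C_0(P)\rangle=\mathrm{Perf}(\mathbb Z[P])$. Every full subcategory $S\subset C_n(P)$ is a $C_0(P)$-module, so $\langle S\rangle$ is $\mathbb Z[P]$-linear.

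For an additive invariant $E$ and a $\mathbb Z[P]$-linear category $\mathcal D$, put
$$\widetilde E(\mathcal D,P)=\Big|\,[n]\mapsto\operatorname*{colim}_{S\subset C_n(P)}E\big(\mathcal D\otimes_{\mathbb Z[P]}\langle S\rangle\big)\Big|,\tag{2.1}$$
where $S$ runs over the full subcategories with finitely many objects. For any monoid $M$ and any $\mathbb Z[M]$-linear category $\mathcal D$, put
$$E(\mathcal D,M)=\operatorname*{colim}_{P\to M,\ P\text{ free}}\widetilde E(\mathcal D,P).\tag{2.2}$$
We write $E(A,M)$ or $E(Y,M)$ when $\mathcal D$ is the category of perfect complexes on a ring $A$ or a scheme $Y$ over $\mathbb Z[M]$. This defines $K(A,M)$.

Three properties follow directly.

* We have $E(\mathcal D,0)=E(\mathcal D)$, and $E=\widetilde E$ on free monoids. The colimit (2.2) is sifted, and $N\mapsto E(\mathcal D,N)$ preserves sifted colimits of animated monoids over $M$. This lets us reduce many statements to free monoids.
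* Translation by the objects of $C_\bullet(P)$ makes $E(\mathcal D,M)$ naturally a module over $\mathbb S[BM^{gp}]$. We write $\mathrm{dlog}\,x$ for the action of $x\in\pi_1BM^{gp}$.
* If $E$ preserves filtered colimits, the inner colimit in (2.1) is $E(\mathcal D\otimes_{\mathbb Z[P]}\langle C_n(P)\rangle)$. For $\mathcal D=\mathrm{Perf}(A)$ these categories are symmetric monoidal, compatibly with all maps. Hence $K(A,M)$ is an $\mathbb E_\infty$-ring, and $\mathrm{THH}(A,M)$ is an $\mathbb E_\infty$-algebra in cyclotomic spectra.

## 3. The residue sequence

**Proposition 3.1.** Let $\mathcal D$ be $\mathbb Z[M\oplus\mathbb Nx]$-linear, and put $\mathcal D/\!/x=\mathcal D\otimes_{\mathbb Z[x]}\mathbb Z[x]/x$. There is a natural cofibre sequence
$$E(\mathcal D/\!/x,M)\xrightarrow{i_*}E(\mathcal D,M)\to E(\mathcal D,M\oplus\mathbb N)\xrightarrow{\rm res}\Sigma E(\mathcal D/\!/x,M).$$
The composite of $\mathrm{dlog}\,x\colon\Sigma E(\mathcal D,M)\to E(\mathcal D,M\oplus\mathbb N)$ with $\mathrm{res}$ is $\pm\Sigma i^*$.

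*Proof.* The functor $\Phi(\mathcal T)=E(\mathcal D\otimes_{\mathbb Z[x]}\mathcal T,M)$ is additive on $\mathbb Z[x]$-linear categories. We have
$$E(\mathcal D,M\oplus\mathbb N)=\Big|[n]\mapsto\operatorname*{colim}_{S\subset C_n(\mathbb N)}\Phi\langle S\rangle\Big|.$$
For free $M$ this holds because $C_n$ preserves products. The general case follows by sifted colimits.

*Step 1: a smaller simplicial object.* Call a poset $T$ *periodic* if it has a free action of $\mathbb Z$ by order automorphisms with $t\le t+1$, and admits an equivariant monotone map to $\mathbb Z$. The quotient category $T/\mathbb Z$ is a $C_0(\mathbb N)$-module. With the product order on $\mathbb Z^{n+1}$, we have $C_n(\mathbb N)=\mathbb Z^{n+1}/\mathbb Z$.

Let $\mathcal O$ be the category of periodic posets with finitely many orbits. Put $\Psi(T)=\operatorname{colim}_S\Phi\langle S/\mathbb Z\rangle$, over the invariant subsets $S\subset T$ with finitely many orbits. These subsets are cofinal in $\mathcal O_{/T}$, since taking images is left adjoint to their inclusion. So $\Psi(T)$ is the colimit of $\Psi|_{\mathcal O}$ weighted by the presheaf $\mathrm{Hom}(-,T)$.

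Consider the simplicial subobject
$$T_n=\{a\in\mathbb Z^{n+1}:a_0\le\dots\le a_n\le a_0+1\}.$$
We claim that $|\Psi(T_\bullet)|\simeq|\Psi(\mathbb Z^{\bullet+1})|$. Weighted colimits preserve colimits in the weight. It therefore suffices to show, for $S\in\mathcal O$, that $\mathrm{Hom}(S,\mathbb Z)^{\bullet+1}$ and $\mathrm{Hom}(S,T_\bullet)$ are contractible. The first is the Čech nerve of a nonempty set.

For the second, choose orbit representatives $s_1,\dots,s_d$. Then $\mathrm{Hom}(S,\mathbb Z)$ is the set of integer points of the nonempty convex set
$$\Omega=\{y\in\mathbb R^d:y_i\le y_j+c\text{ whenever }s_i\le s_j+c\}.$$
The $n$-simplices of $\mathrm{Hom}(S,T_\bullet)$ are the chains $y^0\le\dots\le y^n\le y^0+(1,\dots,1)$ of integer points of $\Omega$. Such chains in $\mathbb Z^d$ are the simplices of the standard triangulation of $\mathbb R^d$, cut out by the hyperplanes $y_i\in\mathbb Z$ and $y_i-y_j\in\mathbb Z$. The set $\Omega$ is a subcomplex, and it is full because it is convex. Hence $|\mathrm{Hom}(S,T_\bullet)|=\Omega$, which is contractible.

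*Step 2: computing $X_\bullet=\Phi\langle T_\bullet/\mathbb Z\rangle$.* The orbits of $T_n$ are represented by $u_0<\dots<u_n$, where $u_j=(0,\dots,0,1,\dots,1)$ has $j$ ones. Let $h_j$ be the object represented by $u_j$, and let $c_j=\mathrm{cofib}(h_{j-1}\to h_j)$ for $1\le j\le n$. The presheaf $c_j$ has value $\mathbb Z[x]/x$ at $u_j$ and vanishes at the other objects. Therefore
$$\mathrm{End}(h_0)=\mathbb Z[x],\qquad\mathrm{End}(c_j)=\mathbb Z[x]/x,\qquad \mathrm{map}(h_0,c_j)=0=\mathrm{map}(c_i,c_j)\quad(i<j).$$
So $h_0,c_1,\dots,c_n$ give a semiorthogonal decomposition, familiar from root stacks. It yields $X_n\simeq X_0\oplus W^{\oplus n}$, with $W=E(\mathcal D/\!/x,M)$.

The $n$ degeneracies $T_1\to T_n$ send $c_1$ to the objects $h_j/h_0$, and $h_j/h_0$ is an iterated extension of $c_1,\dots,c_j$. By additivity, the degeneracies induce a unitriangular map $X_0\oplus W^{\oplus n}\to X_n$, which is an equivalence. Thus $X_\bullet$ is $1$-skeletal, and $|X_\bullet|$ is the cofibre of $d_0-d_1\colon W\to X_0$. Since $d_1c_1=0$ and $d_0c_1=\mathbb Z[x]/x$, this map is $i_*$.

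Finally, $x\in\pi_1B\mathbb Z$ is represented by the $1$-simplex $u_1$. Translation by $u_1$ sends $h_0$ to $h_1$, whose second component is $c_1$. This gives the formula for $\mathrm{res}\circ\mathrm{dlog}\,x$. ∎

**Corollary 3.2.**

(a) $E(Y,\mathbb N^r)$ has a finite filtration, natural in $E$ and $Y$, which starts with $E(Y)$ and has graded pieces $\Sigma^{|J|}E(Y_J)$ for $J\subset\{1,\dots,r\}$. Here $Y_J$ is the derived zero locus of $(x_j)_{j\in J}$.

(b) If $E$ is localizing, so is $E(-,M)$. In particular it satisfies Nisnevich descent. If $E$ is truncating, $E(-,M)$ has the three properties in the first sentence of (Q1).

(c) Let $M'=M\oplus_NN'$ be a homotopy pushout of monoids mapping to $\mathcal O(Y)$, and suppose that $N'$ maps to units. Then $E(Y,M)\simeq E(Y,M')$.

*Proof.* Part (a) follows by induction. Part (b) follows from Proposition 3.1 for free $M$, and then by colimits.

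For (c), first note that $E(Y,M)\simeq E(Y,M\oplus L)$ whenever $L$ maps to units: reduce to free $L$ and use Proposition 3.1. Now apply this to each term of the bar construction $M'=|M\oplus N^{\oplus\bullet}\oplus N'|$. ∎

By (c) there is a natural map $E(A,M)\to E(A[M^{-1}],M)\simeq E(A[M^{-1}])$.

Part (c) also shows that logification of an integral monoid $M$ over an ordinary ring $A$ does not change $E$. Indeed, let $H\subset M$ be the preimage of $A^\times$. Then $H^{gp}$ is a filtered colimit of free $H$-sets and acts freely on the localization $M_H$. So the ordinary pushout $M\oplus_HA^\times$ is a homotopy pushout.

For a classical scheme $X$ with a Zariski log structure $\mathcal M$, define $E(X,\mathcal M)$ by sheafifying $U\mapsto E(U,\mathcal M(U))$ on quasi-compact opens.

**Proposition 3.3.** If $E$ is localizing and $P\to\mathcal M$ is an integral chart, then $E(X,P)\simeq E(X,\mathcal M)$.

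*Proof.* Let $P^a(U)$ be the logification of $P\to\mathcal O(U)$. Then $E(U,P)\simeq E(U,P^a(U))$, and this is a Zariski sheaf. The map $P^a\to\mathcal M$ is a local isomorphism. We must show that it induces a local equivalence on $E$.

Let $N$ be $P^a$ or $\mathcal M$. By the Bousfield–Kan formula for (2.2), $E(U,N(U))$ is a realization of sums, over strings $P_0\to\dots\to P_q$ of free monoids, of the presheaves
$$U\mapsto\bigoplus_{P_q\to N(U)}E(U,P_0).$$
Regard $\mathrm{Hom}(P_q,N)$ as a presheaf of sets on the slice site over $\mathrm{Hom}(P_q,\mathcal M)$. The displayed presheaf is obtained from it by tensoring with a fixed presheaf of spectra, and then applying the left adjoint of restriction to the slice. Both operations preserve local equivalences. ∎

This proves Theorem A(1) and A(2). We need two more facts about truncating invariants.

**Lemma 3.4.** Let $E$ be truncating and $M$ an ordinary monoid.

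(a) Let $Z\subset Y$ be a finitely presented closed subscheme, and suppose that $M$ maps to units on $Y\setminus Z$. Then $E(Y)\to E(Y,M)$ and $E(Z)\to E(Z,M)$ have the same cofibre.

(b) Let $H\subset M$ be a face such that $M\setminus H$ maps to zero on the classical scheme underlying $Y$. Then
$$E(Y,H)\otimes_{\mathbb S[BH^{gp}]}\mathbb S[BM^{gp}]\xrightarrow{\ \simeq\ }E(Y,M).$$

*Proof.* (a) Reduce to free $M$. For $J\ne\emptyset$, the map $Z_J\to Y_J$ is a nilpotent thickening on classical schemes. Apply Corollary 3.2(a).

(b) For a free monoid $P\to M$, let $P_H$ be the preimage of $H$. It is generated by a subset of the basis. Colimits of spaces are universal, so $\operatorname{colim}P_H=H$. We may therefore assume that $H$ is free and $M=H\oplus\mathbb N^c$.

Adjoin the last $c$ generators one at a time. At each step $i^*$ is an equivalence by Corollary 3.2(b). Proposition 3.1 then shows that $(1,\mathrm{dlog}\,x)\colon E(Y,P)\otimes\mathbb S[B\mathbb Z]\to E(Y,P\oplus\mathbb N)$ is an equivalence. ∎

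## 4. Topological Hochschild homology and the trace

**Theorem 4.1.** There is a natural equivalence $\mathrm{THH}(A,M)\simeq\mathrm{logTHH}(A,M)$ of $\mathbb E_\infty$-algebras in cyclotomic spectra. Under it, $BM^{gp}$ acts through an equivalence with the weight zero part of $B^{rep}M$.

*Proof.* Both sides preserve sifted colimits in $M$, so it suffices to give a natural equivalence for free $M=P$.

The category $\mathrm{Perf}(A)\otimes_{\mathbb Z[P]}\langle C_n(P)\rangle$ is generated by the objects of $C_n(P)$, with mapping spectra $A\otimes_{\mathbb S[P]}\mathbb S[\mathrm{Hom}(a,b)]$. The cyclic bar construction therefore identifies its THH with
$$\mathrm{THH}(A)\otimes_{\mathbb S[B^{cy}P]}\mathbb S[B^{cy}C_n(P)].$$
The cyclotomic structure on the last factor comes from repeating cycles of morphisms, as in [NS, §IV.3].

The composite of a cycle of morphisms in $C_n(G)$ is a diagonal element of $G^{n+1}$. Call this element of $G$ the *weight* of the cycle. Let a subscript $P$ denote the part with weight in $P$. There are natural maps
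$$B^{cy}C_\bullet(P)\longrightarrow\big(B^{cy}C_\bullet(G)\big)_P\longleftarrow(B^{cy}G)_P=B^{rep}P.$$
They are maps of commutative monoids under $B^{cy}P$, compatible with the cyclic structure and with repetition of cycles. The right map is an equivalence for each $n$, because $C_0(G)\to C_n(G)$ is an equivalence of categories.

For the left map, fix the cyclic degree $q$. Put $Z_P(m)=\{(m_0,\dots,m_q)\in P^{q+1}:\sum m_j=m\}$. A cycle of weight $m$ in $C_n(P)$ consists of a starting object together with one element of $Z_P(m)$ for each of the $n+1$ coordinates. So, as simplicial sets in $n$,
$$B^{cy}_qC_\bullet(P)=BG\times\coprod_{m\in P}Z_P(m)^{\bullet+1}.$$
The same formula holds for the middle term, with $Z_G(m)$ in place of $Z_P(m)$. These sets are nonempty, so their Čech nerves are contractible. Hence the left map is an equivalence after realization. The formula also shows that the weight zero part is the simplicial group of objects $BG$. ∎

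We now define $\mathrm{tr}$ as the composite
$$K(A,M)\to\mathrm{TC}(A,M)\xrightarrow{\ \alpha\ }\mathrm{TC}\big(\mathrm{THH}(A,M)\big)=\mathrm{logTC}(A,M).$$
Here the middle term is (2.2) for $E=\mathrm{TC}$, and $\alpha$ is the canonical map out of the colimit. The composite is also induced by the traces of the symmetric monoidal categories $\mathrm{Perf}(A)\otimes_{\mathbb Z[P]}\langle C_n(P)\rangle$, so it is an $\mathbb E_\infty$-map.

By (Q2), $\alpha$ is always an equivalence modulo $p$. It is an integral equivalence for free $M$, since the proof of Proposition 3.1 replaces the defining colimit by a finite one.

**Proof of Theorem B.** Modulo $p$, the fibre of $\mathrm{tr}$ is $K^{\inf}(A,M)/p$. For free $M$, this is filtered by shifts of $K^{\inf}/p$ of the ordinary quotient rings $A/(x_j)_{j\in J}$. Quotients of henselian pairs are henselian, and nonzero quotients of strictly henselian rings are strictly henselian. So (Q2) gives (1) and (3) for free $M$, and colimits give them in general.

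For nilpotent $I$, the relative terms of $\mathrm{fib}(K_{\mathbb Q}\to\mathrm{HC}^-)(-,M)$ and $\mathrm{HP}(-,M)$ vanish by Corollary 3.2(b). Hence the relative terms of $K(-,M)_{\mathbb Q}$ and $\Sigma\mathrm{HC}(-,M)$ agree. By Theorem 4.1, $\mathrm{HC}(-,M)$ is log cyclic homology.

For fs $M$, Corollary 5.2 below shows that $\alpha$ is an equivalence. The fibre of $\mathrm{tr}$ is then $K^{\inf}(-,M)$, and Corollary 3.2(b) gives the rest of (2) and (4). ∎

**Lemma 4.2.** Let $\Theta(E)$ be formed from spectra $E(A,M)$, with $A$ a ring, by taking colimits and then a finite limit, using maps given by functoriality and by the actions of the groups $BM^{gp}$. If $\Theta(\mathrm{THH})=0$ and $\Theta(E)=0$ for all truncating $E$, then $\Theta(K)=0$.

*Proof.* The functor $\Theta$ is exact in $E$. By (Q2), $\Theta(\mathrm{TC}/p)=\mathrm{TC}(\Theta(\mathrm{THH}))/p=0$. Since $K^{\inf}$ is truncating, $\Theta(K)/p=0$ for all $p$.

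Similarly $\Theta(\mathrm{HC})=(\Theta(\mathrm{THH})\otimes\mathbb Q)_{hS^1}=0$. The sequence $\Sigma\mathrm{HC}\to\mathrm{HC}^-\to\mathrm{HP}$ and (Q1) now give $\Theta(K)_{\mathbb Q}=0$. ∎

## 5. Subdivisions and log regular schemes

Let $\Sigma$ be a fan in a lattice $N$ with dual lattice $G$. Let $X_\Sigma$ be its toric scheme over $\mathbb Z$, and put $P_\sigma=\sigma^\vee\cap G$. For $Y\to X_\Sigma$, let $Y_\sigma$ be the preimage of $\operatorname{Spec}\mathbb Z[P_\sigma]$, and define the $\mathbb S[BG]$-module
$$E(Y,\Sigma)=\lim_{\sigma\in\Sigma^{op}}E(Y_\sigma,P_\sigma).$$
A map of fans sends each cone to the smallest cone containing its image. This makes $E(Y,\Sigma)$ contravariant in $(Y,\Sigma)$. Given $\Sigma'\to\Sigma$, write $Y'=Y\times_{X_\Sigma}X_{\Sigma'}$.

**Theorem 5.1.** Let $\Sigma'$ be a subdivision of $\Sigma$. Then $E(Y,\Sigma)\simeq E(Y',\Sigma')$ if $E$ is $\mathrm{THH}$, a truncating invariant, or $K$.

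*Proof.* We may compute the limit over $\Sigma'$ by first taking limits over the cones contained in each $\sigma\in\Sigma$. Together with Zariski descent, this reduces the theorem to affine $Y$ and a single cone $\sigma$. By Lemma 4.2, the case of $K$ then follows from the other two.

For THH, the formula $B^{rep}P_\tau=P_\tau\times BG$ gives
$$\mathrm{logTHH}(Y'_\tau,P_\tau)\simeq\mathrm{logTHH}(Y,P_\sigma)\otimes_{\mathbb Z[P_\sigma]}\mathbb Z[P_\tau]\qquad(\tau\in\Sigma').$$
The claim follows from the standard vanishing $\lim_\tau\mathbb Z[P_\tau]=R\Gamma(X_{\Sigma'},\mathcal O)=\mathbb Z[P_\sigma]$.

Now let $E$ be truncating, and allow arbitrary $Y$ and $\Sigma$ again. Write $(D_n)$ for the theorem in lattices of rank at most $n$. The statement $(D_0)$ is trivial. We use an auxiliary statement.

> $(B_n)$ Let $(N',\Sigma')\to(N,\Sigma)$ be a proper map of fans, with $N'\to N$ surjective and $\operatorname{rk}N'\le n$. Then $E(Y,\Sigma)\otimes_{\mathbb S[BG]}\mathbb S[BG']\simeq E(Y',\Sigma')$.

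*$(D_n)$ implies $(B_n)$.* Split $N'=N\times\mathbb Z^c$, and let $\Pi$ be the fan of $\mathbb P^1$. The fans $\Sigma'$ and $\Sigma\times\Pi^c$ have the same support, hence a common subdivision. By $(D_n)$ and induction on $c$, we may assume $\Sigma'=\Sigma\times\Pi$. We may also assume that $\Sigma$ consists of the faces of one cone $\sigma$.

Put $E'(W)=E(Y\times W,P_\sigma)$. Proposition 3.1 on the two charts of $\mathbb P^1$ gives a cofibre sequence
$$E'(\mathrm{pt})^{\oplus2}\xrightarrow{(0_*,\infty_*)}E'(\mathbb P^1)\to E(Y',\Sigma').$$
The first map is identified by naturality of Proposition 3.1 for the categories of complexes supported at $0$ and at $\infty$.

By the projective bundle formula, $(\pi^*,\infty_*)\colon E'(\mathrm{pt})^{\oplus 2}\to E'(\mathbb P^1)$ is an equivalence. So there is a cofibre sequence
$$E'(\mathrm{pt})\xrightarrow{\pi^*}E(Y',\Sigma')\xrightarrow{\mathrm{res}_0}\Sigma E'(\mathrm{pt}).$$
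By Proposition 3.1 it is split by $\mathrm{dlog}$ of the coordinate on $\mathbb P^1$. This is $(B_n)$.

*$(B_{n-1})$ implies $(D_n)$.* Let $Z\subset Y$ and $Z'\subset Y'$ be the preimages of the toric boundaries. By cdh descent, $E(Y)\to E(Z)$ and $E(Y')\to E(Z')$ have the same fibre. By Lemma 3.4(a) on each chart, adding the log structures does not change these fibres. It therefore suffices to prove $E(Z,\Sigma)\simeq E(Z',\Sigma')$.

Let $Y^\rho\subset Y$ and $Y'^\tau\subset Y'$ be the preimages of the orbit closures attached to $\rho\in\Sigma$ and $\tau\in\Sigma'$. Descent for finite closed covers gives
$$E(Z,\Sigma)=\lim_{\rho\in\Sigma\setminus0}E(Y^\rho,\Sigma),\qquad E(Z',\Sigma')=\lim_{\tau\in\Sigma'\setminus0}E(Y'^\tau,\Sigma').$$

Fix $\tau\ne0$, and let $\rho=\rho(\tau)$ be the smallest cone of $\Sigma$ containing it. The orbit closure of $\tau$ is the toric scheme of the fan $\mathrm{Star}(\tau)$, with character lattice $G_\tau=\tau^\perp\cap G$. It meets the chart of $\sigma$ only if $\sigma\supset\tau$. Applying Lemma 3.4(b) to the faces $P_\sigma\cap\tau^\perp$ gives
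$$E(Y'^\tau,\Sigma')\simeq E(Y'^\tau,\mathrm{Star}(\tau))\otimes_{\mathbb S[BG_\tau]}\mathbb S[BG].$$
The same holds, compatibly, for $Y^\rho$. The map $\mathrm{Star}(\tau)\to\mathrm{Star}(\rho)$ is proper and surjective on lattices, and its source has rank less than $n$. So $(B_{n-1})$ gives $E(Y^{\rho(\tau)},\Sigma)\simeq E(Y'^\tau,\Sigma')$.

Finally, for $\rho\neq0$, the poset of nonzero $\tau\subset\rho$ is the face poset of a subdivision of a polytope, so it is contractible. By Quillen's Theorem A, the two limits agree. ∎

**Corollary 5.2.** For an fs monoid $P$, the map $\alpha\colon\mathrm{TC}(Y,P)\to\mathrm{logTC}(Y,P)$ is an equivalence.

*Proof.* The units of $P$ split off, and by Corollary 3.2(c) we may discard them. Then $P=P_\sigma$ for a cone $\sigma$. By Theorem 5.1 for $K$, $K^{\inf}$ and $\mathrm{THH}$, both sides are invariant under subdivision. A smooth subdivision reduces us to monoids $\mathbb N^r\oplus\mathbb Z^s$, and hence to free monoids. ∎

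**Proof of Theorem A(3).** The statement is local. Let $(A,P)$ be log regular, with $P=P_\sigma$.

First suppose that $P=\mathbb N^r$. Then $A$ is regular and $x_1\cdots x_r$ defines a strict normal crossings divisor. For $r=1$, the fibre of $K(A,\mathbb N)\to K(A[1/x])$ is $K(\mathrm{Perf}(A\text{ on }x),\mathbb N)$. By Proposition 3.1 this is the cofibre of $K(A/x)\to K(A\text{ on }x)$, which vanishes by Quillen's dévissage.

For $r>1$, put $y=x_1\cdots x_{r-1}$. Induction for $A$ and $A/x_r$, with the residue sequence for $x_r$, gives $K(A,\mathbb N^r)\simeq K(A[1/y],\mathbb Nx_r)$. The case $r=1$ finishes this case.

In general, choose a smooth subdivision $\Sigma'$ of $\sigma$. Log regularity implies that $\mathrm{Tor}^{\mathbb Z[P]}_{>0}(A,\mathbb Z[P]/\mathfrak a)=0$ for all monomial ideals $\mathfrak a$ [Ka, §6]. Each $\mathbb Z[P_\tau]$ is a filtered union of modules isomorphic to monomial ideals. Hence $A_\tau=A\otimes_{\mathbb Z[P]}\mathbb Z[P_\tau]$ is an ordinary ring.

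The pair $(A_\tau,P_\tau)$ is log étale over $(A,P)$, so it is log regular [Ka, (8.2)]. By the first case and Corollary 3.2(c), $K(A_\tau,P_\tau)\simeq K(A[P^{-1}])$ for every $\tau$. The poset $\Sigma'$ is contractible, so Theorem 5.1 gives $K(A,P)\simeq K(A[P^{-1}])$. ∎

Let $K^{cn}=\tau_{\ge0}K$, an additive invariant.

**Proposition 5.3.** $K^{cn}(A,M)$ is the left Kan extension of $(R,P)\mapsto K(R[P^{-1}])$ from the pairs with $P$ free and $R$ smooth over $\mathbb Z[P]$.

*Proof.* On such pairs all the $Y_J$ are regular, so $K^{cn}(R,P)=K(R,P)=K(R[P^{-1}])$. The category of such pairs over $(A,M)$ is cocartesian over the category of free monoids over $M$. Computing the colimit fibrewise and using Corollary 3.2(a), we need only show that $A\mapsto K^{cn}(A/\!/x_J)$ is left Kan extended from smooth $\mathbb Z[P]$-algebras.

This holds for the groupoid of vector bundles on $A/\!/x_J$ by Mathew's criterion [EHKSY, Proposition A.0.1]. Indeed, this functor preserves filtered colimits and pullbacks of henselian surjections, and it sends henselian surjections to surjections on $\pi_0$. Group completion commutes with sifted colimits, which finishes the proof. ∎

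## 6. Valuation rings

Keep the notation of Theorem C, and write $v$ for the valuation and $\mathfrak m$ for the maximal ideal. A *lattice* in $F^d$ is a free $V$-submodule of rank $d$. The *apartment* of a basis $B$ is the set $\mathcal A_B$ of lattices $\bigoplus_{s\in B}Vt_ss$ with $t_s\in F^\times$. Let
$$\mathrm{Ap}_d=\bigcup_B\mathcal A_B^{\bullet+1}$$
be the simplicial set of tuples of lattices that lie in a common apartment.

**Lemma 6.1.** $\mathrm{Ap}_d$ is contractible.

The proof uses the relation between finite unions of apartments and subdivisions of matroid polytopes, which goes back to work of Dress–Wenzel, Keel–Tevelev and Speyer.

*Proof.* By filtered colimits, it suffices to treat the union over the bases $B$ contained in a finite spanning set $S\subset F^d\setminus0$. Intersections of the simplicial sets $\mathcal A_B^{\bullet+1}$ are empty or contractible. So this union is equivalent to the nerve $\mathcal N$, whose simplices are the sets $\beta$ of bases whose apartments share a lattice.

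Put $w(B)=v(\det B)$. For $a\in\Gamma_{\mathbb Q}^S$, let $\mu(a)$ be the set of bases $B\subset S$ that minimize $w(B)+\sum_{s\in B}a_s$.

*Claim: $\beta$ is a simplex of $\mathcal N$ if and only if $\beta\subset\mu(a)$ for some $a$.*

Let $L$ be a common lattice. Write $L\cap Fs=Vt_ss$ and put $a_s=v(t_s)$. For every basis $B$ we have $w(B)+\sum_Ba_s\ge v(\det L)$, with equality exactly when $L\in\mathcal A_B$. So $\beta\subset\mu(a)$.

Conversely, suppose $\beta\subset\mu(a)$. For $B\in\beta$ and $s\in S$, write $s=\sum_{s'\in B}c^B_{ss'}s'$. Exchanging $s'$ for $s$ and using minimality gives
$$a_{s'}\le a_s+v(c^B_{ss'})\qquad\text{whenever }c^B_{ss'}\ne0.$$
Form the directed graph on $S$ with an edge $s\to s'$ of length $v(c^B_{ss'})$ for each of these inequalities. It has no cycle of negative length. Let $a'_s\in\Gamma$ be the least length of a possibly empty path ending at $s$. Then $a'$ satisfies the same inequalities.

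Choose $t_s$ with $v(t_s)=a'_s$. The inequalities say that, for each $B\in\beta$, the module $L=\sum_{s\in S}Vt_ss$ is generated by the $t_ss$ with $s\in B$. So $L$ is a common lattice. This proves the claim.

By Fourier–Motzkin elimination, the condition in the claim depends only on the signs of finitely many rational linear combinations of the $w(B)$. The criterion is the same in every ordered $\mathbb Q$-vector space. A finite sign pattern that is realized in an ordered $\mathbb Q$-vector space is also realized in $\mathbb R$, again by elimination. So, to describe $\mathcal N$, we may take $w$ and $a$ to be real.

Let $e_B\in\mathbb R^S$ be the indicator vector of $B$, and consider the convex hull of the points $(e_B,w(B))$. The sets $\mu(a)$ are exactly the sets of these points lying on its lower faces. The complex $\mathcal N$ is covered by the full simplices on the $\mu(a)$. This cover has the same nerve as the cover of the lower boundary by its faces, and in both covers the nonempty intersections are contractible. The lower boundary projects homeomorphically onto the convex hull of the $e_B$. Hence $\mathcal N$ is contractible. ∎

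**Proof of Theorem C(1).** Negative K-groups of a connective ring depend only on the reduction of its $\pi_0$. For $V/\!/x_J$, this reduction is zero or a valuation ring, and valuation rings have no negative K-groups [KM]. So $K^{cn}(V,M)\simeq K(V,M)$ by Corollary 3.2(a).

Next we show that the natural map $K^{cn}(V,M)\to\widetilde K^{cn}(V,M)$ is an equivalence. The positive cone of an ordered abelian group is a filtered union of free submonoids [GR, §6.1]. So $M$ is a filtered union of submonoids $V^\times\times P$ with $P$ free. Both functors commute with this union, and they agree on $P$. Both also invert $P\to V^\times\times P$. For the first this is Corollary 3.2(c). For the second it holds because $C_0(V^\times)\to C_n(V^\times)$ is an equivalence of categories.

Let $\mathcal L_n$ be the additive category of finite-dimensional $F$-vector spaces with $n+1$ lattices $L_0,\dots,L_n$ in a common apartment. Morphisms are the linear maps that respect each lattice. Every object is a sum of objects of rank one, and these have the local endomorphism ring $V$. So $\mathcal L_n$ is a Krull–Schmidt category, and in particular it is idempotent complete.

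The assignment $a\mapsto(F;a_0^{-1}V,\dots,a_n^{-1}V)$ identifies $C_n(M)$, up to an equivalence compatible with the simplicial structure, with the category of rank one objects and nonzero maps. Each morphism set is a free $M$-set of rank one. Its derived base change to $V$ is therefore the module of all morphisms in $\mathcal L_n$. Thus $\mathrm{Perf}(V)\otimes_{\mathbb Z[M]}\langle C_n(M)\rangle$ is the category of bounded complexes in $\mathcal L_n$. Its connective K-theory is the group completion of the groupoid $\mathcal L_n^\simeq$.

Group completion commutes with realization. By Lemma 6.1, forgetting the lattices gives an equivalence
$$|\mathcal L_\bullet^\simeq|=\coprod_d(\mathrm{Ap}_d)_{hGL_d(F)}\xrightarrow{\ \simeq\ }\coprod_dBGL_d(F).$$
Hence $K(V,M)\simeq K(F)$. ∎

**Proof of Theorem C(2).** By Theorem B(1) and Lemma 3.4(b), the fibre of the trace modulo $p$ is
$$K^{\inf}(k,M)/p\simeq K^{\inf}(k)/p\otimes_{\mathbb S[BV^\times]}\mathbb S[BF^\times].$$
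This is the colimit of a local system on $B\Gamma$ with fibre $K^{\inf}(k)/p$. The local system is pulled back from the simply connected space $B^2V^\times$. So the associated spectral sequence has terms
$$\textstyle\bigwedge^i(\Gamma/p)\otimes\pi_j(K^{\inf}(k)/p).$$
By (Q2), these vanish when $i+j\ge\dim\Gamma/p+\log_p[k:k^p]-1$. They all vanish if $k$ is separably closed. ∎

**Proof of Theorem C(3).** Using $E(k)\simeq E(k,V^\times)$, consider the two maps
$$\mathrm{cofib}\big(E(V)\to E(V,M)\big)\to\operatorname*{colim}_{0\ne y\in\mathfrak m}\mathrm{cofib}\big(E(V/y)\to E(V/y,M)\big),\tag{6.1}$$
$$E(k)\otimes_{\mathbb S[BV^\times]}\mathbb S[BF^\times]\to E(k,M).\tag{6.2}$$
For $E=K$ or $\mathrm{THH}$, the target of (6.1) is the cofibre of $E(k)\to E(k,M)$. So, by part (1), it suffices to show that both maps are equivalences for $K$. They are equivalences for truncating $E$ by Lemma 3.4, since $V[1/y]=F$. By Lemma 4.2 it remains to treat THH.

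We first show that $B^{cy}M\to B^{rep}M$ is an equivalence in each weight $m\in\mathfrak m\setminus0$. The corresponding statement for $\mathbb N$ holds in all positive weights [Ro, Propositions 3.20 and 3.21]. So it holds for each submonoid $V^\times\times\mathbb N^r$ in which all coordinates of $m$ are positive. These submonoids are cofinal. Indeed, every element of $M$ divides a power of $m$, so one may take the face generated by $m$ in a sufficiently large submonoid.

Put $\mathfrak n=\mathbb S[\mathfrak m\setminus0]$. As an $\mathbb S[M]$-module, it is a sequential colimit of free modules of rank one along multiplications by elements of $\mathfrak m$. Below, tensor products with $\mathfrak n$ are over $\mathbb S[M]$. Since $k\otimes_Vk\simeq k$, we have
$$\mathrm{fib}\big(\mathrm{THH}(V)\to\mathrm{THH}(k)\big)=\mathrm{THH}(V)\otimes\mathfrak n,\qquad\mathrm{THH}(k)\otimes\mathfrak n=0.$$

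The cofibre $Q$ of $\mathbb S[B^{cy}M]\to\mathbb S[B^{rep}M]$ is concentrated in the weights $V^\times$. Hence $Q\otimes\mathfrak n=0$. By Theorem 4.1 and the first formula, (6.1) is an equivalence for THH.

It also follows that, for both $\mathbb S[B^{cy}M]$ and $\mathbb S[B^{rep}M]$, tensoring with $\mathfrak n$ gives the part with weights in $\mathfrak m\setminus0$. The map
$$\mathbb S[B^{cy}M]\otimes_{\mathbb S[BV^\times]}\mathbb S[BF^\times]\to\mathbb S[B^{rep}M]$$
is an equivalence in the weights $V^\times$. So its cofibre $Q'$ satisfies $Q'\otimes\mathfrak n\simeq Q'$. By the second formula, $\mathrm{THH}(k)\otimes_{\mathbb S[B^{cy}M]}Q'=0$. Thus (6.2) is an equivalence for THH. ∎

## 7. The questions of Park and Østvær

**Proof of Theorem D(1).** Put $A=k[x]/x^e$, and consider the natural map
$$E(k)\otimes\mathbb S[B\mathbb Z]\to E(A,\mathbb N).$$
For truncating $E$ it is an equivalence, by nil-invariance and Lemma 3.4(b).

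Taking $E=KH$ and using $K(k)=KH(k)$ shows that the map for $K$ is split injective. Taking $E=K^{\inf}$ shows that the maps for $K$ and for $\mathrm{TC}$ have the same cofibre. By Theorem 4.1, the map for THH is the inclusion of the weight zero part of $\mathrm{logTHH}(A,\mathbb N)$, graded by powers of $x$. So the common cofibre is the positive weight part of $\mathrm{logTC}(A,\mathbb N)$.

This part is computed in [PØ, proof of Theorem 6.1, case $n>0$]. Its homotopy is $\mathbb W_{em-1}(k)$ in degree $2m-1>0$ and zero otherwise. ∎

Here $A$ and $A/\!/x$ have no negative K-groups, so the same formula computes the Kan extension of Proposition 5.3.

For Theorem D(2), we recall the meaning of $\mathbb Z_p^{\rm syn}(i)$ beyond the log quasisyntomic case. It is the $p$-completed left Kan extension from the log polynomial algebras $(\mathbb F_p[\mathbb N^r\oplus\mathbb N^s],\mathbb N^r)$. The divided Frobenius vanishes modulo $p$ on the $(i+1)$-st Nygaard step. So $\mathbb Z_p^{\rm syn}(i)/p$ is built from finitely many Nygaard graded pieces, and hence from exterior powers of the log cotangent complex [BLPO, Proposition 7.4]. The extension therefore agrees with the log quasisyntomic definition and globalizes to a strict étale sheaf. One sets $\mathbb Q_p^{\rm syn}(i)=\mathbb Z_p^{\rm syn}(i)[1/p]$.

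The filtration of [BLPO, Theorem 1.3] extends in the same way. By (Q2), it gives a filtration $\mathrm{Fil}^i$, $i\ge0$, of $\mathrm{logTC}$ of any prelog $\mathbb F_p$-algebra, with graded pieces $\mathbb Z_p^{\rm syn}(i)[2i]$. Let $\phi$ be the map induced by the absolute Frobenius.

**Lemma 7.1.** For every prelog $\mathbb F_p$-algebra, $\mathrm{Fil}^i$ is $(i-1)$-connective, and $\phi-p^i$ acts nilpotently on each homotopy group of $\mathbb Z_p^{\rm syn}(i)$.

*Proof.* For a log polynomial algebra, let $\Omega^\bullet$ be the $p$-completed log de Rham complex of its standard lift, with $\phi$ acting through the standard Frobenius lift. By [PØ, Theorem 3.8 and §6], $\mathbb Z_p^{\rm syn}(i)$ is the fibre of
$$\phi/p^i-1\colon p^{\max(i-\bullet,0)}\Omega^\bullet\to\Omega^\bullet.$$
This map is bijective in degrees $j>i$, because $\phi$ is divisible by $p^j$ on $\Omega^j$. So the fibre has cohomology in degrees at most $i+1$. Completeness of the filtration gives the connectivity bound. Multiplication by $p^i$, viewed as a map from the target to the source, is a nullhomotopy of $\phi-p^i$ on the fibre.

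The connectivity bound passes to colimits and to $p$-completion. Nilpotence does too, since the spectral sequence of a colimit has finitely many terms in each total degree. ∎

**Proof of Theorem D(2).** Nisnevich excision is preserved by inverting $p$. It remains to show that $\mathbb Q_p^{\rm syn}(i)$ sends each strict abstract blow-up square, with base $X$, to a cartesian square.

*Step 1: $X$ has an fs chart $P$.* On derived $\mathbb F_p$-schemes we have $K[1/p]=KH[1/p]$, by a theorem of Weibel extended to dg categories in [Ta]. Hence $K(Y,P)[1/p]=KH(Y,P)[1/p]$, which is a cdh sheaf in $Y$ by Corollary 3.2(b). By Theorem B(4), $\mathrm{logTC}(Y,P)[1/p]$ is a cdh sheaf as well.

Let $C^i$ be the total fibre of $\mathrm{Fil}^i[1/p]$ on the square. We have just shown that $C^0=0$. By Lemma 7.1 and finite affine covers, $C^i$ is $(i-c)$-connective for a constant $c$, and $\phi-p^i$ is nilpotent on each homotopy group of $C^i/C^{i+1}$. So each homotopy group of $C^{i+1}$ is killed by a finite product of operators $\phi-p^j$ with $j>i$.

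Suppose that $C^i=0$. Then $C^i/C^{i+1}\simeq\Sigma C^{i+1}$. Each homotopy group of this spectrum is a rational vector space killed by two coprime polynomials in $\phi$, so it vanishes. By induction all $C^i$ vanish, and so do the graded pieces. This is the claim for $X$.

*Step 2: general $X$.* For $W\to X$ strict étale, let $T(W)$ be the total fibre of $\mathbb Z_p^{\rm syn}(i)$ on the square pulled back to $W$. Then $T$ is an étale sheaf of $\mathbb Z_p$-complexes, and $T[1/p]$ satisfies Nisnevich excision.

The presheaf $T[1/p]$ also satisfies finite Galois descent. Indeed, the Tate cohomology of a finite group with coefficients in a $\mathbb Z_p$-complex is killed by a fixed power of $p$. So inverting $p$ commutes with homotopy fixed points.

Nisnevich excision and finite Galois descent imply étale descent [SAG, Theorem B.7.6.1]. Charts exist étale locally, so Step 1 shows that $T[1/p]$ vanishes on a covering sieve. Hence $T(X)[1/p]=0$. ∎
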